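\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\allowdisplaybreaks

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\sP{\mathsf P}
\newcommand\sX{\mathsf X}
\newcommand\sF{\mathsf F}
\newcommand\pr{\mathsf p}
\newcommand\su{\mathsf u}
\newcommand\se{\mathsf e}
\newcommand\ft{\mathfrak t}
\newcommand\vir{\mathrm{vir}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Div{\operatorname{Div}}
\newcommand\Disc{\operatorname{Disc}}
\newcommand\Res{\operatorname{Res}}
\newcommand\CT{\operatorname{CT}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\RH{R\mathcal Hom_\pi}
\newcommand\Mp{\mathrm{Mp}_2(\Z)}

\numberwithin{equation}{section}
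\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title[Special cycles with coefficients]{Virtual localisation and the modularity of special cycles with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Funke and Millson showed that special cycles with local coefficients have modular generating series in cohomology. We prove this modulo rational equivalence on the moduli space of polarised K3 surfaces, for coefficients in every symmetric power of the primitive cohomology.

The result holds for any smooth projective family of regular surfaces, whatever their geometric genus. The rational equivalences come from virtual localisation on moduli spaces of rank 2 pairs. The Seiberg-Witten curve turns their coefficients into weak Jacobi forms.
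\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\noindent\textbf{Special cycles.}
Kudla and Millson \cite{KM} proved that the cohomology classes of special cycles on orthogonal locally symmetric spaces are Fourier coefficients of modular forms. Kudla \cite{Ku} asked for the same in the Chow groups of Shimura varieties. Borcherds \cite{Bo} proved it for divisors, and higher codimensions follow by \cite{Zh, BR}. On the moduli space of K3 surfaces the special divisors are the Noether-Lefschetz divisors \cite{MP}. Garcia \cite{Ga} treats general period domains in cohomology; see \cite{GT} for a survey.\medskip

\noindent\textbf{Coefficients.}
A Noether-Lefschetz locus carries the extra divisor class $x$ that defines it. Using $x^{\otimes k}$ as a coefficient gives a class in the cohomology of a local system. Funke and Millson \cite{FM} showed that these classes are again modular, with the weight raised by $k$. They are algebraic cycles on the $k$th fibre power of the family, so Kudla's question makes sense for them. But they are no longer divisors, and Borcherds products do not supply the rational equivalences.

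Over modular and Shimura curves this is the higher weight Gross-Kohnen-Zagier problem for Heegner cycles \cite{GKZ}, studied in \cite{Ze, Qi, DP, Du}. For K3 surfaces, Sreekantan \cite{Sr} constructs motivic cycles in degree 2 and asks whether weakly holomorphic modular forms produce such cycles. Pandharipande-Yin \cite{PY} obtain relations on fibre powers of the universal K3 surface from Gromov-Witten theory.\medskip

\noindent\textbf{Results.}
We answer the question for K3 surfaces of every degree and for every $k$. Let $S\to B$ be a smooth family of K3 surfaces over a smooth quasi-projective base, with a polarisation $H$ of degree $d$. For instance, $B$ could be the moduli space with level structure. Write $\bar x$ for the part of a divisor class $x$ orthogonal to $H$, and $\bar x^{[k]}$ for the traceless part of $\bar x\times\cdots\times\bar x$. Letting $x$ run over the classes on the fibres with $(x,H)=\mu$ and $(\bar x,\bar x)=-2n$ gives a cycle
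$$
Z_k(n,\mu)\ \in\ \CH^{k+1}(S\times_B\cdots\times_BS).
$$

\begin{thm*}
For every $k\ge1$, the vector $\big(\sum_nZ_k(n,\mu)\,q^n\big)_{\mu\in\Z/d}$ is a cusp form of weight $\frac{21}2+k$ for the Weil representation, with values in the Chow group.
\end{thm*}

In particular these cycles span a finite dimensional space. This is a special case of Theorem \ref{main} and Corollary \ref{harm}, which need no Shimura variety.

\begin{thm*}
Let $S\to B$ be any smooth polarised family of surfaces with $H^1(\cO)=0$, and let $b=b_2-1>0$. For every $k\ge0$ the series \eqref{Sigma} of virtual Noether-Lefschetz cycles with coefficients $\bar x^{[k]}$ is a modular form of weight $\frac b2+k$ with values in $\CH^{p_g+k}(S\times_B\cdots\times_BS)$.
\end{thm*}

Here classes are shifted by half the canonical class and counted with a sign. We do not treat singular fibres, Siegel modular series, or general orthogonal Shimura varieties.\medskip

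\noindent\textbf{The diagonal.}
For $k\ge2$ the relations involve the diagonal of $S$, so they say something about zero-cycles. When $B$ is a point and $p_g=0$ they recover Bloch's conjecture for regular surfaces, which was recently proved in \cite{OAI}. For K3 surfaces they show that the Hodge class times the primitive part of the diagonal is a combination of the cycles $\bar x\times\bar x$. See Section \ref{conseq}.\medskip

\noindent\textbf{Method.}
In Section \ref{wall} we run Mochizuki's wall crossing for rank 2 pairs \cite{Mo} in families, keeping $k$ marked points unintegrated. Both extreme chambers contribute zero, so the wall terms add up to a relation in the Chow group. Virtual localisation with marked points, on Quot schemes of a single surface, is also the source of the relations in \cite{OAI}.

In Section \ref{eval} we evaluate the wall terms, using the instanton calculations of G\"ottsche-Nakajima-Yoshioka \cite{GNY}. In their application only Seiberg-Witten classes contribute, and the Seiberg-Witten curve is singular. We do the opposite, inserting a high power of the discriminant of the curve to kill those classes. The Noether-Lefschetz cycles survive, weighted by the coefficients of an arbitrary weak Jacobi form which vanishes to high order at the cusp.

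These relations look much too special. But the determinant of the pairs is at our disposal, and in Section \ref{jac} we show that varying it gives every relation that modularity predicts.

\section{The generating series}\label{series}
We work over $\C$, and Chow groups have complex coefficients. Fix a smooth connected quasi-projective variety $B$ and a smooth projective morphism
$$
\pi\colon S\longrightarrow B
$$
whose fibres are connected surfaces with $H^1(\cO)=0$. Let $H$ be a relatively ample line bundle and $K$ the relative canonical bundle; the same letters denote their first Chern classes. We omit pullback maps, write $S^k$ for the fibre power, and write $(\,\cdot\,,\cdot\,)$ for intersection numbers on a fibre. The fibres have invariants
$$
d=(H,H),\quad b=b_2-1,\quad \chi_0=\chi(\cO),\quad \sigma=(K,K)-8\chi_0,\quad \se=b+3=4\chi_0-\sigma.
$$

\subsection{Virtual cycles}
Our perfect obstruction theories come from derived moduli stacks of sheaves and their determinant maps \cite{STV}. To compare them we use Siebert's theorem \cite{Si}: the virtual cycle of a quasi-projective scheme is determined by the scheme and the $K$-theory class of its virtual tangent bundle.

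The relative Picard scheme $\iota\colon\sP\to B$ is a disjoint union of finite $B$-schemes. It has virtual tangent bundle $T_B-R^2\pi_*\cO$, and so a virtual cycle $[\sP]^{\vir}$ of dimension $\dim B-p_g$. Let $\cD$ be a Poincar\'e bundle on $S_\sP$, and set
$$
x\ :=\ c_1(\cD)-\tfrac12K,\qquad\text{so that}\qquad \chi(\cD)=\tfrac12(x,x)-\tfrac18\sigma.
$$
(If $\pi$ has no section then only a power of $\cD$ need exist, but this is enough to define $x$.)

\subsection{Primitive classes}
Put $o:=H^2/d-\pi_*(H^4)/2d^2$ and $\bar H:=H-\pi_*(Ho)$. Then
$$
\pi_*o=1,\qquad \pi_*\bar H^2=d,\qquad \pi_*o^2=\pi_*(\bar Ho)=0.
$$
Therefore the relative correspondence
$$
\pr\ :=\ \Delta-o\times1-1\times o-\tfrac1d\,\bar H\times\bar H\ \in\ \CH^2(S^2)
$$
is a symmetric projector which kills $1$ and $H$. The class $\bar x:=\pr(x)$ does not depend on the choice of $\cD$.

A \emph{$j$-matching} is a set of $j$ disjoint pairs in $\{1,\dots,k\}$. On $S^k_\sP$ we define codimension $k$ classes
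$$
\sX_{k,j}\ :=\sum_{j\text{-matchings}}\ \prod_{\text{pairs }\{i,l\}}\pr_{il}\prod_{i\text{ unmatched}}\bar x_i,
\qquad
\sX_k\ :=\ \sum_j\Big(\frac{E_2}{12}\Big)^{j}\sX_{k,j}.
$$
Here subscripts indicate factors of $S^k$, and $E_2=1-24q-\cdots$ is the Eisenstein series.

\subsection{The theorem}
For $\mu\in\frac d2+\Z$ and a class $\gamma$ on $S^k_\sP$, set
\begin{equation}\label{Sigma}
\Sigma_\mu(\gamma)\ :=\sum_{(x,H)=\mu}(-1)^{(\cD,K)}\,q^{-(\bar x,\bar x)/2}\ \iota_*\big(\gamma\cap[\sP]^{\vir}\big).
\end{equation}
The sum is over connected components of $\sP$. The exponent $\mu^2/2d-(x,x)/2$ is nonnegative by the Hodge index theorem, and each of its values occurs finitely often. Our series is $\Phi_k=(\Phi_{k,\mu})_\mu$, where $\Phi_{k,\mu}:=\Sigma_\mu(\sX_k)$. The automorphisms $x\mapsto x+H$ and $x\mapsto-x$ of $\sP$ preserve $[\sP]^{\vir}$, so
\begin{equation}\label{symm}
\Phi_{k,\mu+d}=(-1)^d\,\Phi_{k,\mu},\qquad \Phi_{k,-\mu}=(-1)^{k+\sigma}\,\Phi_{k,\mu}.
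\end{equation}

Let $q=e^{2\pi i\tau}$ and $y=e^{2\pi iv}$. The $d$ theta functions
$$
\theta_\mu\ :=\ \sum_{j\in\Z}(-1)^{jd}\,q^{(\mu+jd)^2/2d}\,y^{\mu+jd}
$$
form a vector which transforms, in weight $\frac12$ and index $\frac d2$, by a representation $\rho_d$ of $\Mp$ with finite image. For even $d$ it is the Weil representation of the lattice $\langle d\rangle$. Let $\rho$ be $\rho_d$ times the multiplier of $\eta^{-3\sigma}$.

\begin{thm}\label{main}
For every $k\ge0$, the series $\Phi_k$ is a holomorphic modular form of weight $\frac b2+k$ and type $\rho$:
$$
\Phi_k\ \in\ M_{\frac b2+k}(\rho)\otimes\CH^{p_g+k}(S^k).
$$
\end{thm}

If $B'\to B$ is projective and generically finite, the series for $B'$ pushes forward to the series for $B$ multiplied by the degree. Taking $B'$ to resolve a multisection, \emph{we may assume that $\pi$ has a section}.

\section{Wall crossing}\label{wall}
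Given a class on $X\times_BS^k$, with $X$ proper over $B$, we write $\int_{[X]^{\vir}}$ for capping with the virtual cycle and pushing down to $S^k$. We write $\Res_z$ for the coefficient of $z^{-1}$.

\subsection{Simple walls}
Let $\mathfrak X$ be the stack of semistable objects in a GIT problem whose quotient is projective over $B$, and suppose it has a quasi-smooth derived structure. Suppose that its stabilisers are trivial outside a closed substack $Z\times B\mathbb G_m$, on which some line bundle $\cM$ restricts to the weight 1 representation $\ft$.

Perturbing the linearisation by $\cM^{\pm1}$ gives two open subschemes $X_\pm\subset\mathfrak X$. Thaddeus' master space \cite{Th} is the semistable locus in $\PP(\cO\oplus\cM)$, linearised so that $\mathbb G_m$ has opposite nonzero weights on the two sections. It has no stabilisers and is projective over $B$. Scaling the fibres gives a $\C^*$ action with fixed loci $X_+,\,X_-$ and $Z$. The first two have normal line bundles of opposite weights $\pm1$.

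Apply virtual localisation \cite{GP} to a class $\alpha$ pulled back from $\mathfrak X\times_BS^k$. The integral over the master space is polynomial in $z=c_1(\ft)$, so
\begin{equation}\label{simple}
\int_{[X_+]^{\vir}}\alpha-\int_{[X_-]^{\vir}}\alpha\ =\ \pm\Res_z\int_{[Z]^{\vir}}\frac\alpha{e(N^{\vir})}\,.
\end{equation}
Here $N^{\vir}$ is the moving part of the tangent complex of $\mathfrak X$, and the sign depends only on which perturbation is called $X_+$.

\subsection{Pairs}
Fix an even integer $r>0$ with $rd>(K,H)$, and set
$$
L:=rH,\qquad M:=(L,L)=r^2d,\qquad \cL:=K\otimes H^{r}.
$$
Consider the stack of pairs $(E,s)$ on the fibres of $\pi$, where $E$ is a torsion-free sheaf of rank 2 with $\det E\cong\cL$ and fixed Euler characteristic $\chi$, and $0\ne s\in H^0(E)$. In terms of the universal sheaf $\E$, its tangent complex relative to $B$ is the cone on
\begin{equation}\label{tang}
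\RH(\E,\E)_0\oplus\cO\ \longrightarrow\ R\pi_*\E.
\end{equation}
The $H^2$ of this cone is dual to the kernel of the map
$$
\Hom(E,K)\longrightarrow\Hom(E,E\otimes K)\big/H^0(K),\qquad \psi\longmapsto s\circ\psi.
$$
If $\psi\ne0$ then $s\circ\psi$ has rank 1 and so is not scalar. Thus the kernel is zero and the stack is quasi-smooth.

Write $\det\E=\cL\otimes\cM$, with $\cM$ a line bundle on the stack, and set
$$
m:=\tfrac12c_1(\cM),\qquad \su:=\tfrac14c_1(\E)^2-c_2(\E),\qquad \hat u:=\pi_*(o\,\su).
$$
Notice that $\su$ is unchanged by tensoring $\E$ with a line bundle. We will integrate the classes
\begin{equation}\label{alpha}
\alpha\ =\ m^j\,\hat u^{\,i}\,\su_1\cdots\su_k,\qquad j\le\chi-2.
\end{equation}

Let $P_E$ denote the Hilbert polynomial, and let $\delta>0$ be a polynomial of degree at most 1. A pair is \emph{$\delta$-semistable} if every rank 1 subsheaf $F\subset E$ satisfies $2P_F\le P_E+\delta$, and satisfies $2P_F\le P_E-\delta$ if it contains $s$. Such pairs have GIT moduli spaces, projective over $B$ \cite{He, Mo}. The strictly polystable ones are
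\begin{equation}\label{split}
(E_1,s)\oplus E_2,\qquad E_1=I_1(C),\quad E_2=I_2\otimes\cL(-C),
\end{equation}
with $P_{E_2}-P_{E_1}=\delta$. Here $C$ is an effective divisor, possibly empty, and $I_i$ is an ideal of finite colength $n_i$. Since $\deg C$ is bounded there are finitely many walls. At each of them the stabiliser $\mathbb G_m$ scales $E_2$, and \eqref{simple} applies.

\subsection{The wall terms}
Given a $B$-scheme $T$ and a line bundle $\cD$ on $S_T$, introduce characters $\ft_1,\ft_2$ with first Chern classes
$$
z_1=m-a,\qquad z_2=m+a.
$$
Over the product of relative Hilbert schemes $S_T^{[n_1]}\times_TS_T^{[n_2]}$ we set
$$
\cD_1=\cD\otimes\ft_1,\quad \cD_2=\cL\otimes\cD^{-1}\otimes\ft_2,\quad \E_i=\cI_i\otimes\cD_i,\quad \E=\E_1\oplus\E_2.
$$
The two meanings of $m$ agree. Pushing down to $S^k_T$, define
\begin{equation}\label{G}
G_\chi(\alpha)\ :=\sum_{n_1,n_2\,:\ \chi(\E)=\chi}\ \int_{S^{[n_1]}\times S^{[n_2]}}\alpha\,
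\frac{e\big(\RH(\E_1,\E_2)+\RH(\E_2,\E_1)\big)}{e(R\pi_*\E)}\,.
\end{equation}
Its coefficients lie in $\Q[z_1^{\pm1},z_2^{\pm1},a^{-1}]$.

Let $\Div$ be the relative scheme of effective divisors, with universal divisor $\cC$ and virtual tangent bundle $T_B+R\pi_*\cO(\cC)-R\pi_*\cO$. Let $\Div_0$ be the part where $(C,H)\le(K,H)$. It is of finite type and \emph{does not depend on $r$}.

\begin{prop}\label{relation}
For $\alpha$ as in \eqref{alpha} we have, in $\CH^*(S^k)$,
$$
\int_{[\Div_0]^{\vir}}\Res_{z_2}\Big(e(R\pi_*\cD_1)\,G_\chi(\alpha)\Big)\Big|_{z_1=0}
\ +\ {\sum}'\int_{[\sP]^{\vir}}\Res_{z_2}\Res_{z_1}G_\chi(\alpha)\ =\ 0.
$$
In the first term $\cD=\cO(\cC)$. In the second we expand in $|z_1|\ll|z_2|$ and sum over the components with $\frac12(K,H)<(x,H)\le\frac12rd$, counting those with $(x,H)=\frac12rd$ with weight $\frac12$.
\end{prop}

\begin{proof}
The scheme $Z$ of objects \eqref{split} is the zero locus of the tautological section of $\cO(\cC)^{[n_1]}$ on $\Div\times_BS^{[n_1]}\times_BS^{[n_2]}$. This description gives the same virtual tangent class as the fixed part of \eqref{tang}, and so the same virtual cycle. The moving part is
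$$
N^{\vir}\ =\ R\pi_*\E_2-\RH(\E_1,\E_2)-\RH(\E_2,\E_1).
$$
Since $R\pi_*\E_1=R\pi_*\cO(\cC)-\cO(\cC)^{[n_1]}$, the residue $R(E_1,E_2)$ in \eqref{simple} is the integral over $[\Div]^{\vir}$ of the $(n_1,n_2)$ summand of the first integrand in the statement.

If $(C,H)>(K,H)$ then $H^2(\cO(C))=0$. So on the corresponding component of $\sP$ we can write $R\pi_*\cD=[V_0\to V_1]$ with $V_i$ locally free. Then $\Div$ is cut out of $\PP(V_0)$ by a section of $V_1(1)$, compatibly with virtual cycles, and $\cO(\cC)=\cD(1)$. Let $h=c_1(\cO(1))$. Replacing $\cD(1)$ by $\cD$ replaces $(0,z_2)$ by $(h,z_2-h)$, and the shift of $z_2$ does not affect the residue. A polynomial $f(h)$ pushes forward to $\Res_{z_1}f(z_1)/e(R\pi_*\cD_1)$ on $[\sP]^{\vir}$. This gives the second integrand.\medskip

For large $\delta$ there are no semistable pairs. For small $\delta$ we get the space $X$ of pairs with $E$ Gieseker semistable and $s$ in no destabilising subsheaf. Taking $X_+$ to be the side of larger $\delta$ in \eqref{simple}, we find
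\begin{equation}\label{first}
-\int_{[X]^{\vir}}\alpha\ =\ \pm\sum_{P_{E_1}<P_{E_2}}R(E_1,E_2).
\end{equation}

We evaluate the left hand side using a second section, as in \cite{Mo}. Fix $n\gg0$ and let $\nu=P_E(n)$. Consider triples $(E,s,[s'])$ with $E$ semistable and $[s']\in\PP(H^0(E(n)))$, such that no destabilising subsheaf contains both sections. By the Hilbert-Mumford criterion this is GIT semistability when $s$ and $s'$ are given small equal weights. It is another simple wall. Its polystable objects are \eqref{split} with $P_{E_1}=P_{E_2}$ and $s'\in H^0(E_2(n))$. On $X_+$ no destabilising subsheaf contains $s$, and on $X_-$ none contains $s'$, so the sign is the same as before.

Apply \eqref{simple} to $\alpha$ times the Euler class of the tangent bundle of $\PP(H^0(E(n)))$. The three fixed loci contribute as follows.
\begin{itemize}
\item $X_+$ is a $\PP^{\nu-1}$-bundle over $X$, and contributes $\nu\int_{[X]^{\vir}}\alpha$.
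\item Over each object \eqref{split} we get a $\PP^{\nu/2-1}$, whose normal bundle cancels the moving part of the Euler class. The residue is $\frac\nu2R(E_1,E_2)$.
\item Since $rd>(K,H)$, semistability gives $H^2(E)=0$. So over the moduli space of the $(E,[s'])$, the scheme $X_-$ is cut out of a bundle $\PP(V_0)$ by a section of $V_1(1)$, with $\operatorname{rk}V_0-\operatorname{rk}V_1=\chi$. The integrand has degree $j<\chi-1$ in the hyperplane class, so $X_-$ contributes zero.
\end{itemize}
Combined with \eqref{first} this gives
\begin{equation}\label{second}
\sum_{P_{E_1}<P_{E_2}}R(E_1,E_2)+\frac12\sum_{P_{E_1}=P_{E_2}}R(E_1,E_2)\ =\ 0.
\end{equation}

Finally consider the terms with $\deg E_1=\deg E_2$, that is $(x,H)=\frac12rd$. Only the degree $-2$ homogeneous part of a summand of \eqref{G} contributes to the double residue. For fixed $a$ and $m\to\infty$ it is $O(m^{j-\chi})=O(m^{-2})$, so it has no pole along $a=0$. It is therefore a Laurent polynomial in $z_1,z_2$, and the two residues commute. Hence $R(E_1,E_2)=R(E_2,E_1)$. So in \eqref{second} we may instead give weight $\frac12$ to all terms with $\deg E_1=\deg E_2$, which is the claim.
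\end{proof}

\section{Evaluating the walls}\label{eval}
Let $N_{ij}:=\RH(\cD_i,\cD_j)-\RH(\E_i,\E_j)$, introduce a variable $\Lambda$ of degree 3, and set
$$
\langle\alpha\rangle\ :=\ \sum_{n_1,n_2}\Lambda^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}\alpha\,\frac{e\big(\cD_1^{[n_1]}\big)\,e\big(\cD_2^{[n_2]}\big)}{e(N_{12})\,e(N_{21})}\,.
$$
Then $\sum_\chi\Lambda^{-\chi}G_\chi(\alpha)=W\langle\alpha\rangle$, where
$$
W\ :=\ \Lambda^{-\chi(\cD_1)-\chi(\cD_2)}\ \frac{e\big(\RH(\cD_1,\cD_2)+\RH(\cD_2,\cD_1)\big)}{e(R\pi_*\cD_1)\,e(R\pi_*\cD_2)}\,.
$$
In view of the condition $j\le\chi-2$, Proposition \ref{relation} holds with $G_\chi(\alpha)$ replaced by
\begin{equation}\label{test}
\text{the coefficient of $\Lambda^0$ in}\quad \Lambda^2\,W\,\big\langle p(\hat u,m\Lambda,\Lambda)\,\su_1\cdots\su_k\big\rangle,
\end{equation}
for \emph{any} polynomial $p$ in three variables.

\subsection{Reduction to the plane}
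Take for a moment the surface $\C^2$, with tangent weights $\epsilon_1,\epsilon_2$ and $\cD_i=K^{1/2}\otimes\ft_i$. Then $\langle1\rangle$, defined by localisation, is the rank 2 Nekrasov partition function with one fundamental matter field \cite[Section 3]{GNY}. (Our $\Lambda$ is their $\Lambda^3$.) Set
$$
\sF(\epsilon_1,\epsilon_2,a,m,\Lambda)\ :=\ \epsilon_1\epsilon_2\log\langle1\rangle\ =\ \frac{-2m\Lambda}{4a^2-(\epsilon_1+\epsilon_2)^2}+O(\Lambda^2).
$$
It is homogeneous of degree 2. We quote the following, with the perturbative terms written out separately.

\begin{thm}[{\cite[Sections 5 and 6]{GNY}}]\label{gny}
The series $\sF$ is regular at $\epsilon_1=\epsilon_2=0$, with expansion
$$
\sF\ =\ F+\epsilon_1\epsilon_2\,F_\se+\tfrac13(\epsilon_1^2+\epsilon_2^2)\,F_\sigma+O(\epsilon^3).
$$
Define
$$
u:=a^2-\Lambda\partial_\Lambda F,\qquad \kappa:=\partial_au,\qquad q:=\frac{\Lambda^2z_1z_2}{(2a)^8}\,e^{-\partial_a^2F}.
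$$
Then the Seiberg-Witten curve
\begin{equation}\label{SW}
Y^2\ =\ 4X^3+4uX^2+4m\Lambda X+\Lambda^2
\end{equation}
has Weierstrass invariants $g_2=\kappa^4E_4(q)/12$ and $g_3=-\kappa^6E_6(q)/216$. In terms of its discriminant $\Disc=g_2^3-27g_3^2=\kappa^{12}\eta^{24}$,
\begin{equation}\label{genus1}
e^{2F_\se}=\frac\kappa{2a}\,,\qquad e^{8F_\sigma}=\frac{\Disc}{16\Lambda^2a^4z_1z_2}\,.
\end{equation}
\end{thm}

Return to $S_T$. Let $\epsilon_1,\epsilon_2$ now be the Chern roots of the relative tangent bundle, put $\xi:=L-2x$, and define
$$
\cF(s)\ :=\ s\big(a+\tfrac12\xi\big)^2+\sF\big(\epsilon_1,\epsilon_2,\,a+\tfrac12\xi,\,m+\tfrac12L,\,\Lambda e^{-s}\big).
$$
For $I\subset\{1,\dots,k\}$ let $\Delta_I$ be the small diagonal of the corresponding factors.

\begin{prop}\label{local}
As operators on the Chow groups of $S^k_T$,
\begin{equation}\label{cluster}
\big\langle e^{s\hat u}\,\su_1\cdots\su_k\big\rangle\ =\ \exp\big(\pi_*\cF(so)\big)\sum_\Pi\ \prod_{I\in\Pi}\Delta_{I*}\,\cF^{(|I|)}(so),
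\end{equation}
where $\Pi$ runs over the partitions of the set $\{1,\dots,k\}$ and $\cF^{(i)}$ is the $i$th derivative.
\end{prop}

\begin{proof}
By resolution of singularities we may assume that $T$ is smooth. We prove the formula for any two line bundles and any codimension 2 class $o$. Call an expression \emph{standard} if it has the form
$$
\prod_j\pi_*(g_j)\cdot\prod_{I\in\Pi}\Delta_{I*}(f_I),
$$
with $f_I,g_j$ monomials in $\epsilon_1+\epsilon_2,\,\epsilon_1\epsilon_2,\,\xi,\,L$ and $o$. Expanded in $s,\Lambda,m,a^{\pm1}$, the right hand side of \eqref{cluster} has coefficients which are universal linear combinations of standard expressions.

So does the left hand side, by the recursion of \cite{EGL}, which we recall. The nested Hilbert scheme $S^{[n,n+1]}=\PP(\cI)\to S^{[n]}\times_TS$ maps with degree $n+1$ onto $S^{[n+1]}$. Over it the two ideal sheaves differ by $\cO_\Delta\otimes\cO(1)$, and powers of $c_1(\cO(1))$ push down to Segre classes of $\cI$. So we may exchange one point of a Hilbert scheme for an extra factor of $S$. The integrand remains a universal polynomial in $o$ and the Chern classes of $\cI_i,\,\cO_\Delta,\,T_\pi,\,\cD_i,\,\cD_i^{[n_i]}$ and $N_{ij}$. Each power of $\hat u$ supplies one more extra factor. When no points are left we have a polynomial in diagonals and classes on the factors. Pushing down the extra factors gives standard expressions.

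Only this last step uses properness. So the same universal formula holds equivariantly for a disjoint union of copies of $\C^2$ with independent weights, where $\pi_*g=\sum g/\epsilon_1\epsilon_2$ is a sum over the origins.

These examples detect any nonzero combination of standard expressions. Indeed, choose a finest partition $\Pi$ which occurs in it, and restrict to a $k$-tuple of origins whose pattern of coincidences is $\Pi$. Only the terms with partition $\Pi$ survive. They are linearly independent once there are enough copies of $\C^2$, because the sums $\pi_*g$ are then algebraically independent over the weights of the chosen copies.

It remains to check \eqref{cluster} on these examples. Both sides factor over the copies, so consider one. At the origin $\su=(a+\frac12\xi)^2-(n_1+n_2)\epsilon_1\epsilon_2$, whence
$$
\langle e^{s\hat u}\rangle\ =\ \exp\big(\cF(so)/\epsilon_1\epsilon_2\big).
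$$
Inserting $\su_i$ amounts to applying $\epsilon_1\epsilon_2\,\partial/\partial(so)$, and $\Delta_{I*}1$ restricts to $(\epsilon_1\epsilon_2)^{|I|-1}$. So \eqref{cluster} is the chain rule.
\end{proof}

\subsection{Removing the Seiberg-Witten classes}
By \eqref{SW} we can consider $\Disc$ as a polynomial in $u,\,m\Lambda,\,\Lambda$.

\begin{prop}\label{kill}
Let $N_0\ge0$ be an upper bound for $\dim\Div_0+2k$. If $p$ is divisible by $\Disc^{N_0+1}$ then $\Div_0$ does not contribute to the relation given by \eqref{test}.
\end{prop}

\begin{proof}
In $\pi_*\cF(so)$ the coefficient of $s$ is $u$ plus terms of positive codimension. For $j\ge2$ the coefficient of $s^j$ has codimension at least $2j-2\ge j$. So \eqref{cluster} equals $e^{su}\sum_jc_js^j$, with $c_j$ of codimension at least $j$. On $\Div_0\times_BS^k$ this gives
$$
\big\langle p(\hat u,m\Lambda,\Lambda)\,\su_1\cdots\su_k\big\rangle\ =\ \sum_{j\le N_0}c_j\,(\partial_u^jp)(u,m\Lambda,\Lambda).
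$$
Every term is divisible by $\Disc$, which vanishes at $z_1=0$ by \eqref{genus1}. The other factors $c_j$ and $e(R\pi_*\cD_1)W$ are regular there.
\end{proof}

\subsection{The Jacobi variable}
Let primes denote $y\partial_y$, and set
$$
\Theta:=(y^{\frac12}-y^{-\frac12})\prod_{n\ge1}\frac{(1-q^ny)(1-q^n/y)}{(1-q^n)^2}\,,\qquad
\wp:=\frac{E_2}{12}-(\log\Theta)''.
$$
Thus $\wp=\frac1{12}+y+q/y+\cdots$ is the Weierstrass function, expanded in $y$ and $q/y$. By Theorem \ref{gny}, \eqref{SW} is a Tate curve over $\Q(a,m)(\!(\Lambda)\!)$. Its point $(0,\Lambda)$ has a parameter $y$, normalised to have $\Lambda$-adic order 0 or 1, for which
\begin{equation}\label{param}
u=3\kappa^2\wp,\qquad \Lambda=\kappa^3\wp',\qquad 2m\Lambda=\kappa^4\wp''.
\end{equation}
Since $u/3\kappa^2=\frac1{12}+O(\Lambda)$, the order is 1. The last two equations then show that $y$ and $q/y$ lie in $\Q[m,a^{\pm1}][\![\Lambda]\!]$, with leading terms $\Lambda z_2/(2a)^4$ and $\Lambda z_1/(2a)^4$.

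\begin{lem}\label{second derivs}
We have $\Lambda\partial_\Lambda u=\frac13u-\frac1{12}\kappa^2E_2$, and
$$
y=\frac{\Lambda z_2}{(2a)^4}\,e^{-\frac12\partial_a(\partial_a+\partial_m)F},\qquad
\frac{\Theta^2}{\kappa^2}=\frac{(2a)^2}{\Lambda z_2}\,e^{\frac14(\partial_a+\partial_m)^2F}.
$$
\end{lem}

\begin{proof}
Use the coordinates $\kappa,\ t_1=\log q,\ t_2=\log(y^2/q)$, so that $\partial_1=q\partial_q+\frac12y\partial_y$ and $\partial_2=\frac12y\partial_y$. Set
\begin{gather*}
\widehat\Theta=q^{-\frac18}y^{\frac12}\Theta,\qquad J=(\log\widehat\Theta)',\qquad P=-J'=\wp-\tfrac1{12}E_2,\\
m_0=\wp''/2\wp'=m/\kappa,\qquad a_0=3\wp+\tfrac14E_2+2m_0J.
\end{gather*}
The heat equation reads $\partial_1\log\widehat\Theta=\frac12J^2-\frac12\wp-\frac1{12}E_2$. Differentiating it repeatedly and using $\wp'''=12\wp\wp'$ gives
\begin{gather*}
\partial_1J=-JP-\tfrac12\wp',\qquad d\log\wp'=a_0\,dt_1+m_0\,dt_2,\qquad \partial_2m_0=3\wp-m_0^2,\\
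\partial_1m_0=\partial_2a_0=\tfrac32\wp'+2J(3\wp-m_0^2)-m_0P.
\end{gather*}
Now put $\hat a=\kappa a_0,\ \nu=2\kappa J,\ \ell=\log\Lambda$ and $t_3=\log(\kappa^8/\widehat\Theta^8)$. Then
\begin{align}
du&\ =\ \kappa\,d\hat a-\nu\,dm+\kappa^2P\,d\ell,\label{A}\\
\hat a\,dt_1+m\,dt_2&\ =\ \kappa\,d\ell-3\,d\kappa,\label{B}\\
\hat a\,dt_2+m\,dt_3&\ =\ (2m-\nu)\,d\ell+2\,dm+3\,d\nu.\label{C}
\end{align}
Here \eqref{B} is the formula for $d\log\wp'$. The other two follow by substituting the derivatives above, and by homogeneity it is enough to do so at $\kappa=1$. The $d\kappa$ and $dt_2$ coefficients of \eqref{A} are $6\wp$ and $\frac32\wp'$ on both sides. Its $dt_1$ coefficient reduces to
$$
\tfrac14q\partial_qE_2-\tfrac12\wp''+3\wp^2-\tfrac1{48}E_2^2=0,
$$
which holds since $\wp''=6\wp^2-E_4/24$ and $12q\partial_qE_2=E_2^2-E_4$. Both sides of \eqref{C} become
$$
8m_0\,d\kappa+m_0\big(4\wp+\tfrac23E_2-4J^2\big)dt_1+(a_0-4m_0J)\,dt_2.
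$$

Since $\partial_au=\kappa$, \eqref{A} shows that $\hat a-a$ is independent of $a$. It lies in $\Lambda\Q[m][\![\Lambda]\!]$ and has degree 1, so it vanishes. Then \eqref{A} gives $\nu=-\partial_mu$ and $\Lambda\partial_\Lambda u=\kappa^2P$, which is the first claim.

Next let $f$ be $\partial_aF$ or $\partial_mF$. It is homogeneous of degree 1, and differentiating Euler's identity gives
$$
a\,d(\partial_af)+m\,d(\partial_mf)\ =\ (\partial_\ell f)\,d\ell-3\,d(\partial_\ell f).
$$
In the two cases $\partial_\ell f$ equals $2a-\kappa$ and $\nu$ respectively. It follows that \eqref{B} and \eqref{C} also hold when $t_2,t_3$ are replaced by
$$
\log(z_2/z_1)-\partial_a\partial_mF\qquad\text{and}\qquad\log(\Lambda^2z_1z_2)-\partial_m^2F.
$$
These therefore have the same differentials as $t_2,t_3$. They have the same leading terms too, so they equal $t_2,t_3$. Rearranging gives the other two claims.
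\end{proof}

\subsection{The Noether-Lefschetz terms}
We use the weak Jacobi forms of \cite[Section 9]{EZ}, with integral index. They form a ring generated over $\C[E_4,E_6]$ by $\Theta^2,\ \Theta^2\wp$ and $\Theta^4\wp'$. As $E_4$ and $E_6$ are polynomials in $\wp,\wp',\wp''$, any weak Jacobi form of index $M/2$ is $\Theta^M$ times such a polynomial. For $N\in\Z$, say that $\phi$ has \emph{order $\ge N$} if $\eta^{-24N}\phi$ is a weak Jacobi form.

If $\phi$ has index $M/2=r^2d/2$ we can write
$$
\eta^{3\sigma}\phi\ =\ \sum_{l\in\Z}f_l(\tau)\,q^{l^2/2M}y^l,\qquad f_{l+M}=f_l.
$$
We pair it with our generating series by
\begin{equation}\label{pair}
\lambda_r(\phi)\ :=\ \frac1r\sum_{\mu\bmod rd}f_{r\mu}\,\Phi_{k,\mu}.
\end{equation}
Let $\CT$ denote the constant term.

\begin{prop}\label{weakrel}
There is an $N_1$, independent of $r$, with the following property. If $\phi$ has weight $4-k-2\chi_0-\sigma$, index $M/2$ and order $\ge N_1$, then $\CT_q\lambda_r(\phi)=0$.
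\end{prop}

\begin{proof}
Take $N_1\ge N_0+2$. By \eqref{param} there is a homogeneous polynomial $p$ of degree $D=M-k-8-2\chi_0-\sigma$, divisible by $\Disc^{N_0+1}$, such that
$$
\phi\ =\ \eta^{24}\,\Theta^M\kappa^{-D}\,p(u,m\Lambda,\Lambda).
$$
We use this $p$ in \eqref{test}, and apply $\pr^{\otimes k}$ to the resulting relation. By Proposition \ref{kill} only the terms over $\sP$ remain.

By Riemann-Roch, $W$ has degree $2\chi_0+\sigma-M$. So our choice of $D$ makes the double residue of \eqref{test} a class of codimension exactly $k$ on $S^k_\sP$. Expand it by \eqref{cluster}. The projector kills any term with a factor $\Delta_{I*}f$ in which $|I|=1$ and $f$ has codimension 0. Every other factor has codimension at least $|I|$. Equality holds only if $|I|=1$ and $f$ has codimension 1, or $|I|=2$ and $f$ has codimension 0. So only these two kinds of factor occur, and \emph{no class of positive codimension on $\sP$ can contribute}. By Lemma \ref{second derivs} the two kinds project to
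$$
\pr\big(\tfrac12\kappa\,\xi+\tfrac12(\partial_mu)L\big)=-\kappa\,\bar x
\qquad\text{and}\qquad
-(\Lambda\partial_\Lambda u)\,\pr=\big(\tfrac1{12}\kappa^2E_2-\tfrac13u\big)\pr,
$$
and $p(\hat u,m\Lambda,\Lambda)$ may be replaced by $p(u,m\Lambda,\Lambda)$.

To remove the term $-\frac13u$, take each $j$-matching with $j\ge1$, form the relation for the polynomial $(u/3)^jp$ on the unmatched factors, multiply it by $\prod\pr_{il}$, and add it to ours. The sum over $\Pi$ then becomes $(-\kappa)^k\sX_k$.

The codimension 0 parts of $W$ and $\pi_*\cF(0)$ are
\begin{gather*}
\pm(-1)^{(\cD,K)}(2a)^{(\xi,\xi)+2\chi_0}(\Lambda z_1)^{-\chi(\cD_1)}(\Lambda z_2)^{-\chi(\cD_2)},\\
\tfrac18(\xi,\xi)\,\partial_a^2F+\tfrac14(\xi,L)\,\partial_a\partial_mF+\tfrac18M\,\partial_m^2F+\se F_\se+\sigma F_\sigma,
\end{gather*}
where the first sign is the same on all components of $\sP$. Substitute $\xi=L-2x$ and $\chi(\cD_2)=\chi(\cD_1)+\frac12M-(x,L)$. By Theorem \ref{gny} and Lemma \ref{second derivs}, the first line times the exponential of the second is
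$$
\pm(-1)^{(\cD,K)}\,q^{-(x,x)/2}\,y^{(x,L)}\,(\Theta/\kappa)^M\,\eta^{3\sigma}\,\kappa^{2\chi_0+\sigma}.
$$

The coefficient we want is a residue against the form $\Lambda\,d\Lambda\,dz_1dz_2$. Up to nonzero constants this form is
$$
\frac1\kappa\,d\Lambda\,d(m\Lambda)\,du\ \sim\ \frac1\kappa\,\frac{du}\Lambda\,dg_2\,dg_3\ \sim\ \kappa^8\eta^{24}\,\frac{d\kappa}\kappa\,\frac{dq}q\,\frac{dy}y\,.
$$
The powers of $\kappa$ now cancel. Moreover $\kappa,\ y,\ q/y^2$ differ from $z_2,\ \Lambda/z_2^3,\ z_1/z_2$ by units of $\Q[\![\Lambda/z_2^3,z_1/z_2]\!]$, so we may take the residue in the new variables. The relation becomes
$$
{\sum}'\ \CT_q\big(f_{-r\mu}\,\Phi_{k,\mu}\big)\ =\ 0,
$$
summed over $\frac12(K,H)<\mu\le\frac12rd$, with weight $\frac12$ at the upper end.

The term of a component of $\sP$ vanishes if $\chi(\cD)<N_1$, by the order condition. Since $\chi(\cD)\le\mu^2/2d-\sigma/8$, we can increase $N_1$, independently of $r$, so that all terms with $|\mu|\le\frac12|(K,H)|$ vanish. We may then sum over $0\le\mu\le\frac12rd$ with weight $\frac12$ at both ends. The weight of $\phi$ gives $f_{-l}=(-1)^{k+\sigma}f_l$, so by \eqref{symm} the summand is even in $\mu$ and has period $rd$. The sum is therefore $\pm\frac r2\CT_q\lambda_r(\phi)$.
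\end{proof}

\section{Jacobi forms}\label{jac}
We now remove the condition on the order. The pairing \eqref{pair} is linear over functions of $\tau$, and it has two further invariance properties. The first is immediate: for any positive integer $c$,
\begin{equation}\label{pull}
\lambda_{rc}\big(\phi(\tau,cv)\big)\ =\ \lambda_r(\phi).
\end{equation}

For the second, suppose that $4\,|\,r$. Write $\phi=\Theta(2v)^{M/4}g(v)$ with $g$ elliptic. For a half period $t\in\{\frac12,\frac\tau2,\frac{1+\tau}2\}$ set $t^*\phi:=\Theta(2v)^{M/4}g(v+t)$. Translation by $\frac12$ multiplies $f_l$ by $(-1)^l$, and translation by $\frac\tau2$ replaces it by $f_{l-M/2}$. Since $r\mu$ and $r/2$ are even, \eqref{symm} gives
\begin{equation}\label{trans}
\lambda_r(t^*\phi)\ =\ \lambda_r(\phi).
\end{equation}
This uses only the quasi-periodicity of $\phi$ in $v$.

\begin{prop}\label{raise}
Let $\phi$ have index $r^2d/2$ and order $\ge N$. Then there are a multiple $r'$ of $r$ and a form $\phi'$ of the same weight, index $r'^2d/2$ and order $\ge N+1$, such that $\lambda_{r'}(\phi')=\lambda_r(\phi)$.
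\end{prop}

\begin{proof}
Dividing by $\eta^{24N}$, we may assume that $N=0$. Let $w$ be the weight and $\varepsilon\in\{0,1\}$ its parity. By \eqref{pull} we may assume that $4\,|\,r$ and $M\gg|w|$.

We first construct weak Jacobi forms in the kernel of $\lambda_r$. For the three half periods $t,t',t''$ let $e_t=\wp(t)$ and $h_t=(e_t-e_{t'})(e_t-e_{t''})$. Given $0\le i<j$ with $4\varepsilon+2i+2j=M$, set
$$
\psi_t\ :=\ \Theta^M(\wp')^\varepsilon(\wp-e_t)^j.
$$
It has weight $-\varepsilon-2i$, and its Taylor expansion starts with a nonzero constant, independent of $t$, times $v^{\varepsilon+2i}$. The identities $\Theta(2v)=-\Theta^4\wp'$ and $\wp(v+t)-e_t=h_t/(\wp-e_t)$ give
$$
t^*\psi_t\ =\ (-1)^\varepsilon\,h_t^{(j-i)/2}\,\Theta^M(\wp')^\varepsilon(\wp-e_t)^i.
$$
Let $g_t$ be a homogeneous polynomial in $e_t,h_t$ of weight $w+\varepsilon+2i$. Then
\begin{equation}\label{kernel}
\sum_tg_t\,(\psi_t-t^*\psi_t)
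\end{equation}
is symmetric in the $e_t$, so it is a weak Jacobi form of weight $w$. By \eqref{trans} it is killed by $\lambda_r$. We need two cases.
\begin{enumerate}
\item If $w+\varepsilon+2i=0$, take $g_t=1$. Then \eqref{kernel} starts with a nonzero constant times $v^{-w}$.
\item If $w+\varepsilon+2i=4+2c$ with $c\ge0$, take $g_t=(e_{t'}-e_{t''})^2e_t^c$. At $q=0$ we have $e_{1/2}=-\frac16$, while the other two $e_t$ equal $\frac1{12}$. So $g_{1/2}$ vanishes there, as do the other two $h_t$. Hence the $q^0$ term of \eqref{kernel} is a nonzero multiple of
\begin{equation}\label{lead}
(y-y^{-1})^\varepsilon\,(y-2+y^{-1})^i.
\end{equation}
\end{enumerate}

If $v^n$ is the first power in the Taylor expansion of $\phi$, its coefficient is a holomorphic modular form of weight $w+n$. So either $n\ge4-w$, or $n=-w$ and the coefficient is constant. In the second case we subtract a multiple of (1). Thus we may assume that $\phi$ vanishes to order at least $4-w$ at $v=0$.

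The $q^0$ term of $\phi$ is a Laurent polynomial in $y$ of degree at most $M/2$. Apply \eqref{pull} with $c=4$. In terms of the new $M$ the degree is at most $M/8$. So the $q^0$ term is a linear combination of the polynomials \eqref{lead} with $\varepsilon+2i\ge4-w$ and $\varepsilon+i\le M/8$. The second inequality ensures that $i<j$. Subtracting the corresponding forms (2) leaves a weak Jacobi form with no $q^0$ term, which has order $\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(f_\mu)$ be any weakly holomorphic modular form of weight $2-\frac b2-k$ and type $\rho^*$. Then
$$
\phi\ :=\ \eta^{-3\sigma}\sum_{\mu\bmod d}f_\mu(\tau)\,\theta_\mu(\tau,2v)
$$
has weight $4-k-2\chi_0-\sigma$, index $2d$ and order $\ge N$ for some $N\in\Z$. It satisfies $\lambda_2(\phi)=\sum_{\mu\bmod d}f_\mu\Phi_{k,\mu}$. Apply Proposition \ref{raise} until the order is at least $N_1$, and use \eqref{pull} to ensure that $rd>(K,H)$. Proposition \ref{weakrel} gives
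$$
\CT_q\sum_{\mu\bmod d}f_\mu\,\Phi_{k,\mu}\ =\ 0\ \in\ \CH^{p_g+k}(S^k).
$$
The exponents of $\Phi_{k,\mu}$ are nonnegative and lie in $\mu^2/2d-\sigma/8+\Z$. Together with \eqref{symm} this says that $\Phi_k$ is a formal power series of weight $\frac b2+k$ and type $\rho$ at the cusp. By Serre duality \cite[Theorem 3.1]{Bo}, such a series with complex coefficients is a modular form if it pairs to zero with every $(f_\mu)$. So every linear functional on $\CH^{p_g+k}(S^k)$ takes $\Phi_k$ into the finite dimensional space $M_{b/2+k}(\rho)$. This proves the theorem.
\end{proof}

\section{Consequences}\label{conseq}
\subsection{Harmonic coefficients}
Suppose that $b>0$. The traceless part of $\bar x_1\cdots\bar x_k$ is given by the usual formula
$$
\bar x^{[k]}\ :=\ \sum_j\frac{\big(-(\bar x,\bar x)\big)^j}{(b+2k-4)(b+2k-6)\cdots(b+2k-2-2j)}\ \sX_{k,j}.
$$

\begin{cor}\label{harm}
The series $\Sigma(\bar x^{[k]})$ is a modular form of weight $\frac b2+k$ and type $\rho$ with values in $\CH^{p_g+k}(S^k)$. For $k\ge1$ it is a cusp form.
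\end{cor}

\begin{proof}
Let $w=\frac b2+k$. Inverting the definition of $\sX_k$ writes $\Psi:=\Sigma(\sX_{k,0})$ as a sum, over all $j$-matchings, of $(-E_2/12)^j\prod\pr_{il}$ times $\Phi_{k-2j}$. So $\Psi$ is quasimodular of weight $w$, and the operator $\mathfrak d=12\,\partial/\partial E_2$ satisfies $(-\mathfrak d)^j\Psi=j!\,\Sigma(\sX_{k,j})$. Therefore
$$
\Sigma(\bar x^{[k]})\ =\ \sum_j\frac{(-1)^j\,(q\partial_q)^j\,\mathfrak d^j\Psi}{j!\,(w-2)(w-3)\cdots(w-1-j)}\,.
$$
Since $[\mathfrak d,q\partial_q]$ is multiplication by the weight, this is killed by $\mathfrak d$ and so is modular.

The constant term comes from components with $(\bar x,\bar x)=0$. There $\bar x$ is numerically trivial on the fibres. As $H^1(\cO)=0$, it is pulled back from the base, so $\bar x=\pr(\bar x)=0$.
\end{proof}

For K3 surfaces $b=21$ and $\sigma=-16$, so $\rho=\rho_d$ and \eqref{Sigma} has no signs. Over the moduli space, $[\sP]^{\vir}$ is the fundamental cycle of a Noether-Lefschetz divisor wherever $\bar x\ne0$. This gives the first theorem of the Introduction.

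\subsection{The diagonal}
The appearance of $E_2$ in $\Phi_k$ is what controls the diagonal.

\begin{cor}
For a family of K3 surfaces, $c_1(\pi_*K)\cdot\pr\in\CH^3(S^2)$ is a linear combination of the coefficients of $\Sigma(\bar x_1\bar x_2)$.
\end{cor}

\begin{proof}
Modulo those coefficients, $\Phi_2=\frac1{12}E_2\,\Phi_0\cdot\pr$. Both $\Phi_2$ and $\Phi_0\cdot\pr$ are modular and $E_2$ is not, so $\Phi_0\cdot\pr$ vanishes in the quotient. The constant term of $\Phi_{0,0}$ is $c_1(R^2\pi_*\cO)=-c_1(\pi_*K)$.
\end{proof}

Finally let $B$ be a point and $p_g=0$. Let $\pr^{\mathrm{tr}}$ be $\pr$ minus the orthogonal projector onto the primitive divisor classes. Intersect the first $k$ factors of $\Phi_{k+2}$ with a primitive divisor class $\beta$, and apply $\pr^{\mathrm{tr}}$ to the last two. The result is $\frac1{12}E_2\,\Phi_k(\beta)\,\pr^{\mathrm{tr}}$. Here $\Phi_k(\beta)$ is a modular form with complex coefficients. It is nonzero for some $k$ and $\beta$, because distinct exponentials $e^{(\bar x,\beta)}$ are linearly independent. So Theorem \ref{main} forces $\pr^{\mathrm{tr}}=0$, and we recover the theorem of \cite{OAI} for regular surfaces.

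\begin{thebibliography}{GNY}
\bibitem[Bo]{Bo} R.~Borcherds, \emph{The Gross-Kohnen-Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999).
\bibitem[BR]{BR} J.~Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier-Jacobi series}, Forum Math. Pi \textbf{3} (2015).
\bibitem[Du]{Du} T.~Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga-Sato varieties}, arXiv:2611.31153.
\bibitem[DP]{DP} T.~Du and Z.~Peng, \emph{On the central derivatives of $L$-functions and modularity of Heegner cycles}, arXiv:2603.15795.
\bibitem[EZ]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. \textbf{55}, Birkh\"auser, 1985.
\bibitem[EGL]{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001).
\bibitem[FM]{FM} J.~Funke and J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. \textbf{128} (2006).
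\bibitem[Ga]{Ga} L.~Garcia, \emph{Superconnections, theta series, and period domains}, Adv. Math. \textbf{329} (2018).
\bibitem[GNY]{GNY} L.~G\"ottsche, H.~Nakajima and K.~Yoshioka, \emph{Donaldson $=$ Seiberg-Witten from Mochizuki's formula and instanton counting}, Publ. RIMS \textbf{47} (2011), arXiv:1001.5024.
\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).
\bibitem[GT]{GT} F.~Greer and S.~Tayou, \emph{Modularity of special cycles on Shimura varieties: a survey}, arXiv:2603.01251.
\bibitem[GKZ]{GKZ} B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. \textbf{278} (1987).
\bibitem[He]{He} M.~He, \emph{Espaces de modules de syst\`emes coh\'erents}, Internat. J. Math. \textbf{9} (1998).
\bibitem[Ku]{Ku} S.~Kudla, \emph{Special cycles and derivatives of Eisenstein series}, in: Heegner points and Rankin $L$-series, MSRI Publ. \textbf{49}, 2004.
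\bibitem[KM]{KM} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990).
\bibitem[MP]{MP} D.~Maulik and R.~Pandharipande, \emph{Gromov-Witten theory and Noether-Lefschetz theory}, Clay Math. Proc. \textbf{18} (2013).
\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. \textbf{1972}, Springer, 2009.
\bibitem[OAI]{OAI} OpenAI, \emph{Bloch's conjecture for surfaces with $p_g=0$}, preprint, 2026, \texttt{github.com/openai/math}.
\bibitem[PY]{PY} R.~Pandharipande and Q.~Yin, \emph{Relations in the tautological ring of the moduli space of K3 surfaces}, J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem[Qi]{Qi} C.~Qiu, \emph{Modularity and heights of CM cycles on Kuga-Sato varieties}, arXiv:2105.12561.
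\bibitem[STV]{STV} T.~Sch\"urg, B.~To\"en and G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. \textbf{702} (2015).
\bibitem[Si]{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Aspects Math. \textbf{E36}, Vieweg, 2004.
\bibitem[Sr]{Sr} R.~Sreekantan, \emph{Indecomposable motivic cycles on K3 surfaces of degree 2}, arXiv:2401.01052.
\bibitem[Th]{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. \textbf{9} (1996).
\bibitem[Ze]{Ze} S.~Zemel, \emph{A Gross-Kohnen-Zagier type theorem for higher-codimensional Heegner cycles}, arXiv:1306.6463.
\bibitem[Zh]{Zh} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, PhD thesis, Columbia University, 2009.
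\end{thebibliography}

\end{document}
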